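\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\mass}{\operatorname{mass}}
\newcommand{\E}{\mathcal E}
\newcommand{\Zb}{\overline Z}

\title[Expansion of a collisional plasma into vacuum]{On the expansion of a collisional plasma\\ into vacuum in one dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the Vlasov-Poisson-Boltzmann system for one species of charged hard spheres, with positions in $\R$ and velocities in $\R^3$. For localized Lipschitz data of any size we prove that there is a unique global solution, that its density is $O(t^{-1})$ uniformly in space, and that the total number of collisions is finite. The solution therefore scatters along its characteristics. For an uncharged gas the number of collisions is always infinite.
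\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

A slab of identical charged particles released into empty space spreads under its own electric field, while the particles collide with one another. For hard spheres and planar symmetry, the distribution function $f(t,x,v)\ge0$, with $x\in\R$ and $v=(u,\xi)\in\R\times\R^2$, solves the Vlasov-Poisson-Boltzmann system
\begin{equation}\label{VPB}
\begin{aligned}
&\partial_tf+u\partial_xf+E\partial_uf=Q^+(f,f)-\nu[f]f,\\
&E(t,x)=\frac12\int_\R\sgn(x-y)\rho(t,y)\,dy,\qquad \rho=\int_{\R^3}f\,dv.
\end{aligned}
\end{equation}
With $w=v-v_*$ and $d\sigma$ the uniform probability measure on $\mathbb S^2$,
\[
Q^+(a,b)(v)=\iint|w|\,a(v')b(v_*')\,d\sigma dv_*,\qquad \nu[a](v)=\int|w|\,a(v_*)\,dv_*,
\]
where $v'=\frac12(v+v_*+|w|\sigma)$ and $v_*'=\frac12(v+v_*-|w|\sigma)$. The physical constants have been scaled out, at no cost since the data will be arbitrary. We prescribe the data at time $t=1$.

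In three space dimensions, strong solutions of this system are known near vacuum \cite{G01,DYZ} and near Maxwellians \cite{G02}, while large data give renormalized solutions \cite{L94}. The theory near vacuum, like that of the Boltzmann equation \cite{IS}, rests on the integrability in time of the collision frequency. In one dimension this fails: free transport gives $\rho\sim t^{-1}$, and the field does not decay at all. To our knowledge, global existence of strong solutions of \eqref{VPB} for large data has been open, and their long-time behavior has been open even for small data.

We settle global existence, decay and scattering without any smallness assumption. A \emph{strong solution} is a nonnegative, locally Lipschitz solution for which $\ip{v}^kf$ and $\ip{v}^{k-1}\nabla_{x,v}f$ are bounded and $f$ has bounded mass, locally in time. We write $\Phi_t(x,v)=(X(t),U(t),\xi)$ for the flow of $\dot X=U$, $\dot U=E(t,X)$ starting at time $1$, and
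\[
n(t):=\iiint|v-v_*|\,f(t,x,v)f(t,x,v_*)\,dvdv_*dx
\]
for the total collision rate.

\begin{theorem}\label{thm:main}
Let $k>7$ and $A>0$, and let $f_0\ge0$ be a Lipschitz function of mass $m$ with
\begin{equation}\label{data}
\ip{x}^3\ip{v}^kf_0+\ip{v}^{k-1}|\nabla_{x,v}f_0|\le A .
\end{equation}
Then \eqref{VPB} has a unique strong solution on $[1,\infty)$ with $f(1)=f_0$. It is $C^1$ if $f_0$ is. For $t\ge2$, with constants depending only on $A$ and $k$, the following holds.
\begin{enumerate}
\item[(i)] The density decays:
\begin{equation}\label{decay}
\norm{\rho(t)}_{L^\infty}\lesssim t^{-1},\qquad \int_t^{2t}\norm{\rho(s)}_{L^2}^2\,ds\lesssim t^{-\frac12}\log t .
\end{equation}
\item[(ii)] The number of collisions is finite, and there is $f_\infty\in L^1(\R\times\R^3)$ with
\begin{equation}\label{scat}
\int_t^\infty n(s)\,ds+\norm{f(t)\circ\Phi_t-f_\infty}_{L^1}\lesssim t^{-\frac14}(\log t)^{\frac12}.
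\end{equation}
\item[(iii)] We have $\int|2x/t^2-E(t,x)|\,\rho(t,x)\,dx\lesssim t^{-1}$. For $f_\infty$-almost every $(x,v)$ the quantities $2X(t)/t^2$ and $U(t)/t$ have a common limit $e(x,v)$, and the image of $f_\infty\,dxdv$ under $e$ is the Lebesgue measure on $[-\frac m2,\frac m2]$.
\end{enumerate}
\end{theorem}

\begin{remark}
Some comments on earlier work and on the scope of the result are in order.
\begin{enumerate}
\item For the uncharged Boltzmann equation in one space dimension, large data go back to Arkeryd \cite{A88} and Cercignani \cite{C95,C05}. Strong solutions were obtained by Biryuk, Craig and Panferov \cite{BCP} and by Wynter \cite{W} for kernels truncated at small relative velocities. The closest result to ours is that of Zhu \cite{Z}, who propagates pointwise bounds for uncharged hard spheres on every finite time interval, without smallness. Our existence statement is its counterpart for a plasma. We do not use \cite{Z}, but we claim no novelty for finite-time arguments that do not involve the field.

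\item Part (ii) has no analogue without the field. Proposition \ref{prop:neutral} shows that an uncharged gas of positive finite mass undergoes infinitely many collisions, however small it is. In \eqref{VPB} the repulsion switches the collisions off. In particular, the distribution $\iint f\,dxdu$ of transverse velocities converges in $L^1(\R^2)$.

\item Without collisions, the uniform profile in (iii) was found by Batt, Kunze and Rein \cite{BKR}; see also \cite{S07}. Huang \cite{H} proves large data modified scattering for the collisionless equation with a repulsive harmonic potential.

\item The first rate in \eqref{decay} is that of free transport, and the second is faster. We do not claim that either is sharp: by (iii), the density is of order $t^{-2}$ on average. The repulsive sign is used throughout. Attractive forces, several species of opposite charge and periodic boundary conditions are not covered.
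\end{enumerate}
\end{remark}

\subsection{Discussion of proofs}
The strategy shares two features with the work of Iacobelli, Rossi and Widmayer \cite{IRW} on the screened Vlasov-Poisson equation, which builds on \cite{IPWW}. There, the change of variables $v\mapsto a=x-tv$ bounds $t^d\rho$, to leading order, by a \emph{$Z$-norm}: the supremum over $v$ of the integral of the distribution in $a$. This low order norm is kept bounded, while stronger norms are allowed to grow. We use a related norm that tolerates both a large field and collisions.

\subsubsection{Linear decay}
Let $g=\int f\,d\xi$. Call a curve in the $(x,u)$-plane \emph{descending} if $x$ is nondecreasing and $u$ is nonincreasing along it. On such a curve $da=|dx|+t|du|$, and we set
\[
Z(t):=\sup_{\Gamma\text{ descending}}\int_\Gamma g(t)\,\big(|dx|+t|du|\big).
\]
Horizontal lines give the $Z$-norm of \cite{IRW}, and vertical lines give $t\rho\le Z$. Since $\partial_xE\ge0$, the backward flow maps descending curves to descending curves and increases their length element. Hence transport cannot increase $Z$, whatever the size of the field. This norm is the main new tool of the paper.

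\subsubsection{Nonlinear propagation}
A collision spreads the longitudinal velocity uniformly over an interval of length $|w|$, an averaging effect exploited in \cite{BCP}. Combined with the dispersive change of variables, it gives two closed inequalities for $Z$ (Proposition \ref{prop:Z}).

The first says that doubling $Z$ costs at least $c/\log Z$ collisions. We show that only $o(\log t)$ collisions occur up to time $t$, which yields the very weak bound $\log Z\lesssim t^{1/6}$. The weighted supremum norm of $f$ enters its own estimate only through a logarithm, so this suffices for global existence.

The second inequality uses that the plasma concentrates near the \emph{increasing} curve $u=tE(t,x)$. Only a mass $O(t^{-2/3})$ then lies near any descending curve, and over $[t,2t]$ the relative growth of $Z$ is $O(t^{-2/3}\log(tZ))$. The weak bound makes this summable, so $Z$ is bounded.

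The resulting rate $t^{-1}$ just fails to be integrable. To cross this borderline we use the repulsion once more: a characteristic that stays in a region of density $t^{-1}$ separates exponentially from its neighbors, and few characteristics have room to do so.

\section{Control of collisions}\label{sec2}

We write $\norm{a}_l=\sup\ip{v}^l|a|$ and $\rho_l[a]=\int\ip{v}^l|a|\,dv$, as well as
\[
\rho_l=\rho_l[f],\qquad j=\int uf\,dv,\qquad w_1=u-u_*,\qquad N(s,t)=\int_s^tn .
\]
As usual $f_*,f',f_*'$ are the values of $f$ at $v_*,v',v_*'$, and $\mass_t(S)$ is the integral of $f(t)$ over $S$. Unless stated otherwise, constants depend only on $A$ and $k$. The involution $(v,v_*,\sigma)\mapsto(v',v_*',w/|w|)$ preserves $|w|$ and the measure $dvdv_*d\sigma$. In particular
\begin{equation}\label{weak}
\int Q^+(f,f)\varphi\,dv=\iiint|w|ff_*\,\varphi(v')\,d\sigma dv_*dv .
\end{equation}

\subsection{Local theory and moments}
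The following statement is proved in Appendix \ref{app}.

\begin{proposition}[Local theory]\label{prop:local}
Under \eqref{data} there is a unique maximal strong solution, defined on an interval $[1,T^*)$, and it is $C^1$ if $f_0$ is. It conserves mass, satisfies
\begin{equation}\label{field}
|E|\le\tfrac m2,\qquad\partial_xE=\rho,\qquad\partial_tE=-j,
\end{equation}
and $\rho_3(t,x)\to0$ as $|x|\to\infty$. Let $M(t)=2+\sup_{1\le s\le t}\norm{f(s)}_k$. Then:
\begin{enumerate}
\item[(a)] $\log M(t)\le Ct+C\int_1^t\norm{\rho_1(s)}_{L^\infty}ds$.
\item[(b)] If $T<\infty$ and $M$ is bounded on $[1,T)$, then $T^*>T$, and $\norm{\nabla_{x,v}f}_{k-1}$ is bounded on $[1,T]$ in terms of $A,k,T$ and $M(T)$.
\item[(c)] On bounded time intervals on which $M$ is bounded, $f(t)$ depends continuously in $\norm{\cdot}_{k-1}$ on the data, when these satisfy \eqref{data} and are measured in $\norm{\cdot}_{k-1}+\norm{\cdot}_{L^1}$.
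\end{enumerate}
\end{proposition}

We measure the distance to the curve $u=tE$ by
\[
\E(t):=\iint\big(|u-tE(t,x)|^2+|\xi|^2\big)f\,dvdx .
\]
This is close to the rescaled energies of \cite{BKR,DR}. Its dissipation is the quantity $B(t):=\iiint w_1^2ff_*\,dvdv_*dx$ used by Bony \cite{B} and Cercignani \cite{C95}.

\begin{lemma}[Moments]\label{lem:mom}
For $1\le t<T^*$ we have
\begin{gather}
\E(t)+\int_1^tsB(s)\,ds=\E(1)\lesssim1,\label{energy}\\
\int\big|x-\tfrac{t^2}2E\big|\rho\,dx\lesssim t,\qquad\iint(|x|+|v|^2)f\,dvdx\lesssim t^2.\label{moments}
\end{gather}
If $\mathcal U$ is a nonincreasing function on an interval $\mathcal I$, then
\begin{equation}\label{conc}
\mass_t\big\{x\in\mathcal I,\ |u-\mathcal U(x)|\le t^{\frac13}\big\}\lesssim t^{-\frac23}.
\end{equation}
\end{lemma}

\begin{proof}
At each point $x$, the function $\psi=|u-tE|^2+|\xi|^2$ is a collision invariant. By \eqref{field},
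\[
(\partial_t+u\partial_x+E\partial_u)\psi=-2t(u-tE)(u\rho-j).
\]
Therefore
\[
\partial_t\int\psi f\,dv+\partial_x\int u\psi f\,dv=-2t\Big(\rho\int u^2f\,dv-j^2\Big)=-t\iint w_1^2ff_*\,dvdv_* .
\]
Integrate against a cutoff $\chi(x/R)$. The flux term vanishes as $R\to\infty$, because $\rho_3$ is bounded and tends to zero at infinity. This gives \eqref{energy}.

For $\phi=x-t^2E/2$ and smooth $\eta$, \eqref{field} gives
\[
\partial_t(\rho\,\eta(\phi))+\partial_x(j\,\eta(\phi))=\eta'(\phi)(j-tE\rho).
\]
Moreover $\int|j-tE\rho|\,dx\le(m\E)^{1/2}$. Approximating $|\cdot|$ by bounded $\eta$ with $|\eta'|\le1$ proves the first bound in \eqref{moments}. The second follows from it, \eqref{energy} and $|E|\le m/2$.

Finally let $R=t^{1/3}$. The set $\{|u-tE|>R\}$ has mass at most $\E/R^2$. The rest of the set in \eqref{conc} lies over $\{x\in\mathcal I:|tE(t,x)-\mathcal U(x)|\le2R\}$. Any two points $x_1<x_2$ there satisfy
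\[
t\int_{x_1}^{x_2}\rho\,dx=tE(t,x_2)-tE(t,x_1)\le4R+\mathcal U(x_2)-\mathcal U(x_1)\le4R,
\]
so this part has mass at most $4R/t$.
\end{proof}

\subsection{The number of collisions}
Until the end of the proof of Proposition \ref{prop:global} we assume that
\begin{equation}\label{pos}
f_0\ge\delta e^{-|v|^2-\ip{x}}\qquad\text{for some }\delta>0 .
\end{equation}
This only serves to justify the $H$-theorem, and no estimate will depend on $\delta$. Let
\begin{gather*}
D(t):=\frac14\int|w|(f'f_*'-ff_*)\log\frac{f'f_*'}{ff_*}\,d\sigma dv_*dvdx,\\
\mu(r):=\sup_{1\le t<T^*}\ \sup_{u_0\in\R}\ \mass_t\{|u-u_0|\le r\}.
\end{gather*}

\begin{lemma}[Entropy]\label{lem:ent}
We have
\begin{equation}\label{entropy}
\iint f(t)\log^+f(t)\,dvdx+\int_1^tD\,ds\lesssim1+\log t,
\end{equation}
and $\mu(r)\to0$ as $r\to0$, at a rate depending only on $A$ and $k$.
\end{lemma}

\begin{proof}
On a compact time interval $\nu[f]\le C\ip{v}$. Dropping the gain term and integrating along characteristics, \eqref{pos} gives $|\log f|\le C(\ip{v}^2+|x|)$ there, with $C$ depending on $\delta$ and on the solution. Both collision terms are integrable against this weight, since $\rho_3$ is bounded and $\int\ip{x}\rho<\infty$. The usual symmetrization is thus legitimate and gives $\frac{d}{dt}\iint f\log f=-D$.

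For $\psi\ge0$ we have $f\log^-f\le f\psi+e^{-\psi-1}$. With $\psi=t^{-2}(|x|+|v|^2)+5\log t$ and \eqref{moments} we get $\iint f\log^-f\lesssim1+\log t$, and \eqref{entropy} follows.

Let $r\le1$ and $t_1>1$. For $t\ge t_1$, \eqref{conc} bounds $\mass_t\{|u-u_0|\le r\}$ by $Ct_1^{-2/3}$. For $t\le t_1$ we distinguish the regions $\{|x|+|\xi|>R\}$, $\{f>L\}$ and the remainder. This gives the bound
\[
Ct_1^2R^{-1}+C(1+\log t_1)(\log L)^{-1}+CLR^3r .
\]
We conclude by choosing $t_1$, then $R$ and $L$, and then $r$.
\end{proof}

The next proof combines two classical devices: an interaction functional of the type introduced by Tartar \cite{T} and Bony \cite{B}, and the comparison of gain and loss through the entropy production \cite{A88,DL,C95}. The field contributes with a favorable sign.

\begin{proposition}[Counting collisions]\label{prop:count}
For every $\varepsilon>0$ there is $C_\varepsilon$ such that
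\[
N(1,t)\le C_\varepsilon+\varepsilon\log t,\qquad1\le t<T^*.
\]
\end{proposition}

\begin{proof}
For $r>0$ split $n=n_<+n_\ge$ according to whether $|w|<r$ or $|w|\ge r$. Let $N_<$, $N_\ge$ and $\mathcal D$ be the integrals of $n_<$, $n_\ge$ and $D$ over $[1,t]$.

\textbf{Transverse collisions.} For $K\ge2$ and $a,b>0$,
\[
a\le Kb+\frac2{\log K}(a-b)\log\frac ab .
\]
Apply this with $a=ff_*$ and $b=f'f_*'$, and integrate against $|w|$ over $\{|w_1|<|w|/2K\}$, intersected with $\{|w|<r\}$ or with $\{|w|\ge r\}$. In the term containing $f'f_*'$, the involution turns the constraint on $w_1$ into $|\sigma_1|<1/2K$, a set of measure $1/2K$. This term thus equals $\frac12n_<$ or $\frac12n_\ge$ and can be absorbed. Hence each of $n_<$, $n_\ge$ is at most twice its part with $|w|\le2K|w_1|$, plus $16D/\log K$.

We use a parameter $K$ for $n_<$ and a parameter $K'$ for $n_\ge$. With $\mathcal C(t):=\iiint|w_1|ff_*\,dvdv_*dx$ and \eqref{energy}, we obtain
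\begin{equation}\label{transverse}
N_<\le4K\int_1^t\mathcal C\,ds+\frac{16\mathcal D}{\log K},\qquad N_\ge\le\frac{8K'^2}r\,\E(1)+\frac{16\mathcal D}{\log K'} .
\end{equation}

\textbf{Crossings.} Let
\[
\Lambda(t,x,u)=\iint\sgn(x-y)\sgn(u-u_*)g(t,y,u_*)\,dydu_*,\qquad I(t)=\iint\Lambda g\,dxdu,
\]
so that $|I|\le m^2$. To differentiate $I$, replace $\sgn$ by smooth, odd, nondecreasing approximations $S$. The transport terms contribute the integral of
\[
S'(x-y)\,(u-u_*)S(u-u_*)+S(x-y)\big(E(t,x)-E(t,y)\big)S'(u-u_*)
\]
against $g(x,u)g(y,u_*)$. The first term converges to $2\mathcal C$. The second is nonnegative because $E$ is nondecreasing. By \eqref{weak}, in the limit
\[
\frac{dI}{dt}\ge2\mathcal C+2\int|w|ff_*\big(\Lambda(t,x,u')-\Lambda(t,x,u)\big)\,d\sigma dv_*dvdx .
\]
Since $|u'-u|\le|w|$, the difference in brackets is at most $2\mu(r)$ in absolute value if $|w|<r$, and at most $2m$ in any case. Therefore
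\begin{equation}\label{crossing}
\int_1^t\mathcal C\,ds\le m^2+2\mu(r)N_<+2mN_\ge .
\end{equation}

\textbf{Conclusion.} Given $K$, choose $r$ with $16K\mu(r)\le1$. Then \eqref{transverse} and \eqref{crossing} give
\[
N_<\le8Km^2+16KmN_\ge+\frac{32\mathcal D}{\log K}.
\]
By \eqref{entropy}, the claim follows on taking first $K$ and then $K'$ large.
\end{proof}

\section{Global existence and decay}\label{sec3}

\subsection{Linear analysis: dispersive estimates}
A descending curve is a Lipschitz map $\lambda\mapsto(y(\lambda),p(\lambda))\in\R^2$ on a compact interval, with $y'\ge0\ge p'$. We define
\[
Z(t)=\sup\int g(t,y,p)\,(y'-tp')\,d\lambda,\qquad\Zb(t)=\max\Big\{2,\ \sup_{1\le s\le t}Z(s)\Big\},
\]
the first supremum being over all descending curves. Vertical segments show that
\begin{equation}\label{rhoZ}
\norm{\rho(t)}_{L^\infty}\le t^{-1}Z(t).
\end{equation}
By \eqref{data}, $Z(1)\le\int\sup_ug(1)\,dx+\int\sup_xg(1)\,du\lesssim1$.

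\begin{lemma}[Transport of descending curves]\label{lem:curve}
Let $(Y,P)(s,\lambda)$ be the characteristic that passes through the point $(y(\lambda),p(\lambda))$ of a descending curve at time $t$. Put
\[
\alpha=\partial_\lambda Y,\qquad\beta=-\partial_\lambda P,\qquad\ell(s)=\alpha(s)+s\beta(s).
\]
For $1\le s<t$, the curve $\Gamma_s=(Y,P)(s,\cdot)$ is descending and is the graph of a nonincreasing function. Moreover
\begin{equation}\label{lengths}
\ell(t)\le\ell(s),\qquad\ell(t)\le\frac t{t-s}\,\alpha(s),\qquad\beta(t)\le\beta(s).
\end{equation}
\end{lemma}

\begin{proof}
The flow is $C^1$ since $\partial_xE=\rho$ is continuous, and
\[
\partial_s\alpha=-\beta,\qquad\partial_s\beta=-\rho(s,Y)\alpha .
\]
As $\rho\ge0$ and $\alpha(t),\beta(t)\ge0$, both $\alpha$ and $\beta$ are nonnegative and nonincreasing on $[1,t]$. Hence $\partial_s\ell=-s\rho\alpha\le0$ and
\[
\alpha(s)\ge\alpha(t)+(t-s)\beta(t)\ge\tfrac{t-s}t\,\ell(t).
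\]
If $\alpha(s)=0$, this forces $\alpha(t)=\beta(t)=0$, and so $\beta(s)=0$. Thus $\Gamma_s$ is a graph.
\end{proof}

Next we compute $q(t,x,p):=\int Q^+(f,f)(t,x,p,\xi)\,d\xi$. Since $\sigma_1$ is uniformly distributed on $[-1,1]$, \eqref{weak} gives
\begin{equation}\label{q}
q(t,x,p)=\iint ff_*\,\mathbf 1_{\{|2p-u-u_*|\le|w|\}}\,dvdv_*\le\rho(t,x)^2 .
\end{equation}
Both sides of the identity are continuous in $p$, so it holds everywhere. On the domain of integration $|p-u|\le|w|$. In the same way, from $\ip{v'}\le\ip{v}+\ip{v_*}$,
\begin{equation}\label{q1}
q_1:=\int\ip{v}Q^+(f,f)\,d\xi\le2\rho\rho_1 .
\end{equation}
We also have $Q^+(f,f)\le CM^2\ip{v}^{1-k}$, by Lemma \ref{lem:gain}.

\begin{proposition}[Growth of the $Z$-norm]\label{prop:Z}
The function $\Zb$ is finite and continuous on $[1,T^*)$. For $1\le t_0\le t\le2t_0$ and $t<T^*$,
\begin{align}
\Zb(t)&\le\Zb(t_0)+C\Zb(t)\sqrt{N(t_0,t)\log\Zb(t)}+C,\label{Z1}\\
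\Zb(t)&\le\Zb(t_0)+Ct_0^{-\frac23}\,\Zb(t)\log\big(t\Zb(t)\big).\label{Z2}
\end{align}
\end{proposition}

\begin{proof}
Fix a descending curve at time $t$. Along characteristics the derivative of $g$ is at most $q$. By the first inequality in \eqref{lengths},
\begin{equation}\label{duhamel}
\int g(t,y,p)\,\ell(t)\,d\lambda\le Z(t_0)+\int_{t_0}^tG(s)\,ds,\qquad G(s):=\int q(s,Y,P)\,\ell(t)\,d\lambda .
\end{equation}
The same inequality gives
\[
G(s)\le\int\sup_pq\,dx+s\int\sup_xq\,dp\le m\norm{\rho(s)}_{L^\infty}+CsM(s)^2 .
\]
So $\Zb$ is finite and locally Lipschitz. The right-hand sides of \eqref{Z1} and \eqref{Z2} are nondecreasing in $t$, so it remains to bound $\int_{t_0}^tG\,ds$. We abbreviate $\Zb=\Zb(t)$ and use the variable $h=(t-s)/t\in(0,\frac12]$, noting that $t/s\le2$.

\textbf{Dyadic bounds.} For $\omega\in2^{\mathbb Z}$ let $q_\omega$, $G_\omega$, $n_\omega$ be the parts of $q$, $G$, $n$ with $\omega\le|w|<2\omega$. We claim that
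\begin{equation}\label{three}
tG_\omega(s)\le\min\Big\{8\omega\Zb^2,\ \frac{t\,n_\omega(s)}{h\omega},\ \frac{C\Zb}{h\omega^2}\Big\}.
\end{equation}
By \eqref{q} and \eqref{rhoZ},
\[
q_\omega(s,x,p)\le\frac{\Zb}s\int_{|z|\le2\omega}g(s,x,p+z)\,dz .
\]
Vertical translates of $\Gamma_s$ are descending and $\ell(t)\le\ell(s)$, so $G_\omega\le4\omega\Zb^2/s$. This is the first bound.

For the other two we use the dispersive change of variables $\lambda\mapsto Y(s,\lambda)$. By \eqref{lengths}, $\ell(t)\,d\lambda\le h^{-1}dY$, and so
\[
G_\omega\le h^{-1}\iiint_{\omega\le|w|<2\omega}ff_*\,dvdv_*dx\le\frac{n_\omega}{h\omega}.
\]
If $|w|\ge R$, then $v$ or $v_*$ is at distance at least $R/2$ from $(sE(s,x),0)$. Thus
\begin{equation}\label{hot}
\iiint_{|w|\ge R}ff_*\,dvdv_*dx\le\frac{8\E(s)}{R^2}\norm{\rho(s)}_{L^\infty}\lesssim\frac{\Zb}{sR^2},
\end{equation}
and $R=\omega$ gives the third bound.

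\textbf{Proof of \eqref{Z1}.} By the first bound in \eqref{three}, the scales $\omega<\Zb^{-2}$ contribute $O(1)$ to $\int G\,ds=\int tG\,dh$. For $\omega>\Zb^3$, the geometric mean of the first and third bounds is $C\Zb^{3/2}(h\omega)^{-1/2}$, so these scales also contribute $O(1)$.

There remain $O(\log\Zb)$ scales. For each of them let $N_\omega=\int_{t_0}^tn_\omega$. We use the first bound for $h\le h_0$ and the second for $h>h_0$, and optimize:
\[
\int_{t_0}^tG_\omega\,ds\le\inf_{h_0>0}\Big(8\omega\Zb^2h_0+\frac{N_\omega}{\omega h_0}\Big)\lesssim\Zb\sqrt{N_\omega}.
\]
Since $\sum_\omega N_\omega=N(t_0,t)$, the Cauchy-Schwarz inequality yields \eqref{Z1}.

\textbf{Proof of \eqref{Z2}.} Summing the minimum of the first and third bounds over $\omega$ gives
\begin{equation}\label{near}
tG(s)\lesssim\Zb^{\frac53}h^{-\frac13}.
\end{equation}
Now let $\Gamma_s$ be the graph of $\mathcal U:\mathcal I\to\R$ and let $R=s^{1/3}$. We split \eqref{q} at $|w|=R$ and use \eqref{conc} and \eqref{hot}:
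\[
hG(s)\le\int_{\mathcal I}q(s,x,\mathcal U(x))\,dx\lesssim\frac{\Zb}s\Big(\mass_s\{x\in\mathcal I,\ |u-\mathcal U(x)|\le R\}+R^{-2}\Big)\lesssim\Zb s^{-\frac53}.
\]
Hence $tG\lesssim\Zb t^{-2/3}h^{-1}$. We integrate this over $h>(t\Zb)^{-1}$ and \eqref{near} over $h\le(t\Zb)^{-1}$. The sum is $O(\Zb t^{-2/3}\log(t\Zb))$, as required.
\end{proof}

\subsection{Nonlinear analysis}

\begin{proposition}[Global bounds]\label{prop:global}
We have $T^*=\infty$ and $\sup_{t\ge1}Z(t)\lesssim1$. Moreover, $M(T)$ is bounded in terms of $A$, $k$ and $T$.
\end{proposition}

\begin{proof}
\textbf{A weak bound on $Z$.} Let $C$ be the constant in \eqref{Z1}, and fix an integer $i_0\lesssim1$ with $2^{i_0}\ge\max\{\Zb(1),2C\}$. For $i\ge i_0$ let $t_i$ be the first time at which $\Zb=2^i$, if there is one. By \eqref{Z1} there is $c>0$ such that, whenever $t_{i+1}$ exists,
\[
t_{i+1}>2t_i\qquad\text{or}\qquad N(t_i,t_{i+1})\ge c/i .
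\]
Suppose that $t_J\le T<T^*$. The first alternative holds for at most $L=\lfloor\log_2T\rfloor$ indices $i<J$. Therefore
\[
N(1,T)\ge\sum_{i_0+L\le i<J}\frac ci\ge c\log\frac J{i_0+L}.
\]
Using Proposition \ref{prop:count} with $\varepsilon=c/12$, we conclude that
\begin{equation}\label{rough}
\log\Zb(T)\lesssim(1+\log T)\,e^{N(1,T)/c}\lesssim T^{\frac16},\qquad1\le T<T^*.
\end{equation}

\textbf{Global existence.} Fix $T<\infty$, and let $t<\min\{T,T^*\}$. In this step $C_T$ depends only on $A,k,T$. By \eqref{rhoZ} and \eqref{rough}, $\rho\le C_T$. Since $E$ is bounded, $\ip{v}$ changes at most by a factor $C_T$ along characteristics. Let $(Y,P)(s,p)$ be the characteristic through $(x,p)$ at time $t$. Duhamel's formula gives
\[
\rho_1(t,x)\le C_T+C_T\int_1^t\int_\R q_1(s,Y,P)\,dp\,ds .
\]
Lemma \ref{lem:curve}, applied to vertical segments, shows that $dp\le|dP|$ and $dp\le|dY|/(t-s)$. The first of these bounds the inner integral by $CM(t)^2$. By \eqref{q1} and \eqref{moments}, the second bounds it by
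\[
\frac2{t-s}\int\rho\rho_1\,dx\le\frac{C_T}{t-s}.
\]
Splitting the time integral at $t-s=M(t)^{-2}$, we find $\norm{\rho_1(t)}_{L^\infty}\le C_T\log M(t)$. Proposition \ref{prop:local}(a) and Gr\"onwall's inequality give $M(t)\le C_T$. By Proposition \ref{prop:local}(b), $T^*=\infty$.

\textbf{The uniform bound on $Z$.} Inserting \eqref{rough} into the logarithm in \eqref{Z2} gives
\[
\Zb(2t)\le\Zb(t)+Ct^{-\frac12}\Zb(2t),\qquad t\ge1.
\]
Choose $\tau\lesssim1$ with $C\tau^{-1/2}\le\frac12$. Then
\[
\sup_t\Zb(t)\le\Zb(\tau)\prod_{i\ge0}\big(1-C(2^i\tau)^{-\frac12}\big)^{-1}\lesssim1,
\]
where $\Zb(\tau)$ is controlled by \eqref{rough}.
\end{proof}

We now remove assumption \eqref{pos}. Given $f_0$ as in Theorem \ref{thm:main}, the data $f_0+\delta e^{-|v|^2-\ip{x}}$, $0<\delta\le1$, satisfy \eqref{data} with a common constant. The corresponding solutions are global and obey the bounds of Proposition \ref{prop:global} uniformly in $\delta$. By Proposition \ref{prop:local}(c), they converge to $f$ on compact subintervals of $[1,T^*)$. So $f$ inherits the bounds on $M$ and $\rho$, and $T^*=\infty$ by Proposition \ref{prop:local}(b). This proves global existence and
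\begin{equation}\label{rho1t}
\norm{\rho(t)}_{L^\infty}\lesssim t^{-1}.
\end{equation}

\section{Scattering}\label{sec4}

\subsection{Improved decay}
Two consequences of \eqref{rho1t} are immediate. First, $q\le\rho^2\lesssim t^{-2}$, so integration along characteristics gives $g\lesssim1$. Second, writing $|w|\le|v-(tE,0)|+|v_*-(tE,0)|$ and using \eqref{energy},
\begin{equation}\label{nbound}
n(t)\le2\,\E(t)^{\frac12}\Big(\int\rho^3dx\Big)^{\frac12}\lesssim t^{-\frac12}\norm{\rho(t)}_{L^2}\lesssim t^{-1}.
\end{equation}

\begin{proposition}[Decay beyond free transport]\label{prop:L2}
For $t\ge2$ we have $\int_t^{2t}\norm{\rho(s)}_{L^2}^2ds\lesssim t^{-1/2}\log t$.
\end{proposition}

\begin{proof}
By \eqref{rho1t} we may assume that $t$ is large. Let $(Y,P)(s;y,p)$, $t\le s\le2t$, be the characteristic that starts from $(y,p)$ at time $t$. This flow preserves area, so
\begin{equation}\label{L2lag}
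\int_t^{2t}\norm{\rho(s)}_{L^2}^2ds=\iint\int_t^{2t}\rho(s,Y)\,g(s,Y,P)\,ds\,dydp .
\end{equation}
Let $\mathcal R=[-t^3,t^3]^2$. If $(y,p)\notin\mathcal R$, then $|Y|+t|P|\ge t^3/2$, because $E$ is bounded. By \eqref{moments}, such points carry a mass $O(t^{-1})$ at each time $s$. By \eqref{rho1t}, they contribute $O(t^{-1})$ to \eqref{L2lag}.

On $\mathcal R$ we use that
\[
g(s,Y,P)\le\tilde g(y,p):=g(t,y,p)+\int_t^{2t}q(s',Y,P)\,ds' .
\]
Here $\tilde g\lesssim1$, and $\iint\tilde g=m+N(t,2t)\lesssim1$ by \eqref{nbound}.

The function $J=\partial_yY$ solves $\ddot J=\rho(s,Y)J$ with $J(t)=1$ and $\dot J(t)=0$. Thus $\kappa=\dot J/J$ solves $\dot\kappa+\kappa^2=\rho$ with $\kappa(t)=0$. By \eqref{rho1t} and comparison, $0\le\kappa\lesssim t^{-1/2}$. It follows that
\begin{equation}\label{riccati}
\int_t^{2t}\rho(s,Y)\,ds=\kappa(2t)+\int_t^{2t}\kappa^2ds\lesssim t^{-\frac12}\big(1+\log J(2t)\big).
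\end{equation}
On the other hand, since $|E|\le m/2$,
\[
\int_{-t^3}^{t^3}J(2t)\,dy=Y(2t;t^3,p)-Y(2t;-t^3,p)\le2t^3+\tfrac m2t^2 .
\]
Hence $\iint_{\mathcal R}J(2t)\lesssim t^6$. From $\log J\le6\log t+t^{-6}J$ and the two bounds on $\tilde g$, we get
\[
\iint_{\mathcal R}\tilde g\,\big(1+\log J(2t)\big)\,dydp\lesssim\log t .
\]
With \eqref{riccati}, this bounds the contribution of $\mathcal R$ to \eqref{L2lag} by $Ct^{-1/2}\log t$.
\end{proof}

\subsection{Asymptotic behavior}
\begin{proof}[End of the proof of Theorem \ref{thm:main}]
Part (i) consists of \eqref{rho1t} and Proposition \ref{prop:L2}. By \eqref{nbound} and the Cauchy-Schwarz inequality,
\[
N(t,2t)\lesssim\Big(\int_t^{2t}\norm{\rho}_{L^2}^2ds\Big)^{\frac12}\lesssim t^{-\frac14}(\log t)^{\frac12},
\]
and we sum this over dyadic times. The profile $\gamma(t)=f(t)\circ\Phi_t$ satisfies $\norm{\partial_t\gamma}_{L^1}\le2n(t)$. It therefore converges, in $L^1$ and almost everywhere, to a limit $f_\infty$, and (ii) follows.

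The bound in (iii) is contained in \eqref{moments}. Let $e(t)=E(t,X(t))$. By \eqref{field},
\[
\dot e=U\rho-j=\int(U-u_*)\,g(t,X,u_*)\,du_*,\qquad\text{so}\qquad\iint\gamma\,|\dot e|\,dvdx\le n(t).
\]
Thus $\int_1^\infty\gamma|\dot e|\,dt<\infty$ almost everywhere. At almost every point where $f_\infty>0$, it follows that $e(t)$ has a limit $e$. Since $\ddot X=e(t)$, both $U/t$ and $2X/t^2$ converge to $e$.

Finally, $E(t,\cdot)+m/2$ is the distribution function of $\rho(t)$. The image of $\gamma(t)\,dxdv$ under $e(t)$ is therefore the Lebesgue measure on $[-\frac m2,\frac m2]$ for every $t$, and this passes to the limit.
\end{proof}

We close by showing that the field is responsible for part (ii).

\begin{proposition}[The uncharged gas]\label{prop:neutral}
Let $f\ge0$ be a solution of $\partial_tf+u\partial_xf=Q^+(f,f)-\nu[f]f$ on $[1,\infty)\times\R\times\R^3$, of positive finite mass and with $n\in L^1_{\rm loc}([1,\infty))$. Then $\int_1^\infty n\,dt=\infty$.
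\end{proposition}

\begin{proof}
Otherwise $\gamma(t,a,v)=f(t,a+tu,v)$ converges in $L^1$ to some $f_\infty\ne0$. By the change of variables $a=t(p-u)$ and the continuity of translations in $L^1$,
\[
F_t(p,\xi):=t\int f(t,tp,u,\xi)\,du=\int\gamma\Big(t,a,p-\frac at,\xi\Big)da\longrightarrow F_\infty(p,\xi):=\int f_\infty(a,p,\xi)\,da
\]
in $L^1(\R^3)$. Since $|w|\ge|\xi-\xi_*|$, Fatou's lemma gives
\[
\liminf_{t\to\infty}\,t\,n(t)\ge\iiint|\xi-\xi_*|\,F_\infty(p,\xi)F_\infty(p,\xi_*)\,d\xi d\xi_*dp>0 .
\]
This contradicts the integrability of $n$.
\end{proof}

\appendix
\section{Proof of the local theory}\label{app}

At large velocities the gain term is dominated by a fraction of the loss term. Estimates of this kind go back to Carleman \cite{Ca}; see also \cite{GMM}. We prove the version that we need.

\begin{lemma}\label{lem:gain}
Let $k>7$. There are $\theta<1$ and $C$, depending only on $k$, such that for $a\ge0$ and any $b$,
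\begin{align}
Q^+(a,a)&\le\norm{a}_k\ip{v}^{-k}\big(\theta\nu[a]+C\rho_1[a]\big),\label{gain1}\\
2|Q^+(a,b)|&\le\norm{b}_{k-1}\ip{v}^{1-k}\big(\theta\nu[a]+C\norm{a}_k\big).\label{gain2}
\end{align}
\end{lemma}

\begin{proof}
We may assume that $b\ge0$. In our normalization, Carleman's representation \cite{Ca} reads
\[
Q^+(a,b)(v)=\frac1\pi\int_{\R^3}\frac{a(p)}{|p-v|}\int_{\Pi}b(z)\,dz\,dp,\qquad\Pi=\{z:(z-v)\cdot(p-v)=0\}.
\]
Here $p,z\in\R^3$ stand for $v',v_*'$. The measure is thus symmetric in $(p,z)$, and $|p|^2+|z|^2\ge|v|^2$ on its support. Let $l\in\{k-1,k\}$, and let $\varepsilon>0$ be small.

Consider first the region $|v|\ge1/\varepsilon$, $|p|\le\varepsilon|v|$. There
\[
\ip{z}^2\ge(1-\varepsilon^2)\ip{v}^2,\qquad\ip{v}^2\le(1+\varepsilon^2)(1-\varepsilon)^{-2}|p-v|^2 .
\]
For any plane $\Pi$, polar coordinates give $\int_{\Pi\cap\{\ip{z}\ge R\}}\ip{z}^{-l}dz\le\frac{2\pi}{l-2}R^{2-l}$. Hence this region contributes at most
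\[
\frac{2+O(\varepsilon)}{l-2}\,\norm{b}_l\ip{v}^{-l}\nu[a]\le\frac\theta2\,\norm{b}_l\ip{v}^{-l}\nu[a],
\]
with $\theta<1$ if $\varepsilon$ is small, because $l>6$. By symmetry, the region $|v|\ge1/\varepsilon$, $|z|\le\varepsilon|v|$ contributes at most $\frac\theta2\norm{a}_k\ip{v}^{-k}\nu[b]$.

In the remaining region $\ip{v}\le C\min\{\ip{p},\ip{z}\}$. Where $|z-v|\le|p-v|$, the inner integral is over a disc of area at most $\pi|p-v|^2$, and $|p-v|\le C\ip{p}$. This part is at most $C\norm{b}_l\ip{v}^{-l}\rho_1[a]$. By symmetry, the other part is at most $C\norm{a}_l\ip{v}^{-l}\rho_1[b]$.

Taking $b=a$ and $l=k$ gives \eqref{gain1}. Taking $l=k-1$ and using $\nu[b]\le\ip{v}\rho_1[b]\le C\ip{v}\norm{b}_{k-1}$ gives \eqref{gain2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local}]
Let $\mathcal T_E=\partial_t+u\partial_x+E\partial_u$. Suppose that $\nu\ge0$ and
\[
|(\mathcal T_E+\nu)b|\le\ip{v}^{-l}\big(\Theta\nu+R(t)\big),
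\]
with $\Theta$ a constant. Integrating along characteristics and using $\int\nu e^{-\int\nu}\le1$, we get
\begin{equation}\label{linear}
\norm{b(t)}_l\le e^{l\norm{E}_{L^\infty}(t-t_0)}\Big(\norm{b(t_0)}_l+\Theta+\int_{t_0}^tR\,ds\Big).
\end{equation}
We always apply this on intervals so short that the exponential factor times $\theta$ is less than $1$.

\textbf{Existence.} Let $E_0$ be the field of $f_0$. Set $f^0=f_0$ and
\[
E^i=E_0-\int_1^t\!\int uf^i\,dv\,ds,\qquad(\mathcal T_{E^i}+\nu[f^i])f^{i+1}=Q^+(f^i,f^i),\qquad f^{i+1}(1)=f_0 .
\]
The iterates are nonnegative and Lipschitz. The collision terms commute with translations in $x$ and $v$. So for any first order derivative $\partial$ in $(x,v)$,
\begin{equation}\label{deriv}
(\mathcal T_{E^i}+\nu[f^i])\partial f^{i+1}=2Q^+(f^i,\partial f^i)-\nu[\partial f^i]f^{i+1}-[\partial,\mathcal T_{E^i}]f^{i+1},
\end{equation}
where the commutator is bounded by $(1+|\partial_xE^i|)|\nabla_{x,v}f^{i+1}|$. By \eqref{gain1}, \eqref{gain2} and \eqref{linear}, the bound
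\[
\sup_{1\le t\le1+\tau}\max\Big\{\norm{f^i}_k,\ \max_\partial\norm{\partial f^i}_{k-1}\Big\}\le\frac2{1-\theta}\max\Big\{\norm{f_0}_k,\ \max_\partial\norm{\partial f_0}_{k-1}\Big\}
\]
passes from $i$ to $i+1$, provided that $\tau$ is small in terms of its right-hand side, $m$ and $k$.

The differences $d^i=f^i-f^{i-1}$ satisfy
\begin{equation}\label{diff}
(\mathcal T_{E^i}+\nu[f^i])d^{i+1}=2Q^+(f^i,d^i)-Q^+(d^i,d^i)-\nu[d^i]f^i-(E^i-E^{i-1})\partial_uf^i .
\end{equation}
By \eqref{gain1}, $|Q^+(d,d)|\le C\norm{d}_k\norm{d}_{k-1}\ip{v}^{1-k}$. Together with \eqref{gain2} and \eqref{linear}, this gives
\[
\sup_t\norm{d^{i+1}}_{k-1}\le e^{C\tau}(\theta+C\tau)\sup_t\norm{d^i}_{k-1}.
\]
For small $\tau$ the iterates therefore converge to a Lipschitz solution $(f,E)$ of the kinetic equation coupled with $\partial_tE=-j$. The continuity equation gives $\partial_xE=\rho$, and since $E$ is bounded, so is the mass.

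For any strong solution, and for the one just constructed, $\rho(t)$ is integrable and Lipschitz. It thus tends to zero at infinity. So do $\rho_3\le R^3\rho+CMR^{6-k}$ and $j$. The continuity equation then shows that mass is conserved, and that $\partial_tE=-j$ with $E(1)=E_0$ is equivalent to the formula for $E$ in \eqref{VPB}. This proves existence and \eqref{field}.

\textbf{Uniqueness and (c).} The difference $d=f-\tilde f$ of two strong solutions satisfies the analogue of \eqref{diff},
\[
(\mathcal T_E+\nu[f])d=2Q^+(f,d)-Q^+(d,d)-\nu[d]\tilde f-(E-\tilde E)\partial_u\tilde f ,
\]
and $\norm{(E-\tilde E)(t)}_{L^\infty}\le\norm{d(1)}_{L^1}+C\int_1^t\norm{d}_{k-1}ds$. The same estimates, on successive short intervals, bound $\norm{d(t)}_{k-1}$ by a multiple of $\norm{d(1)}_{k-1}+\norm{d(1)}_{L^1}$. The gradient bounds needed for (c) are provided by (b).

\textbf{Proof of (a) and (b).} Let $S(t)=\sup_{[t_0,t]}\norm{f}_k$, where $t-t_0$ is small in terms of $m$ and $k$. By \eqref{gain1} and \eqref{linear}, after absorbing the term containing $\theta$,
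\[
S(t)\le C\norm{f(t_0)}_k+C\int_{t_0}^tS\,\norm{\rho_1}_{L^\infty}ds .
\]
Gr\"onwall's inequality and iteration give (a).

If $M$ is bounded, then \eqref{deriv} without superscripts is a linear system for $\nabla_{x,v}f$, with $\partial_xE=\rho$ bounded. By \eqref{gain2} and \eqref{linear}, $\norm{\nabla_{x,v}f}_{k-1}$ grows at most exponentially. The local construction can then be restarted with a uniform time step, which proves (b).

Finally, the same estimates show that this linear system has a unique solution of finite norm, obtained by an iteration that preserves continuity. So $f$ is $C^1$ if $f_0$ is.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A88} L.~Arkeryd, \emph{Existence theorems for certain kinetic equations and large data}, Arch. Rational Mech. Anal. 103 (1988), 139--149.
\bibitem{BKR} J.~Batt, M.~Kunze and G.~Rein, \emph{On the asymptotic behavior of a one-dimensional, monocharged plasma and a rescaling method}, Adv. Differential Equations 3 (1998), 271--292.
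\bibitem{BCP} A.~Biryuk, W.~Craig and V.~Panferov, \emph{Strong solutions of the Boltzmann equation in one spatial dimension}, C. R. Math. Acad. Sci. Paris 342 (2006), 843--848.
\bibitem{B} J.-M.~Bony, \emph{Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann en dimension 1 d'espace}, Journ\'ees \'Equations aux D\'eriv\'ees Partielles, Saint-Jean-de-Monts, 1987.
\bibitem{Ca} T.~Carleman, \emph{Probl\`emes math\'ematiques dans la th\'eorie cin\'etique des gaz}, Almqvist \& Wiksell, Uppsala, 1957.
\bibitem{C95} C.~Cercignani, \emph{Weak solutions of the Boltzmann equation and energy conservation}, Appl. Math. Lett. 8 (1995), 53--59.
\bibitem{C05} C.~Cercignani, \emph{Global weak solutions of the Boltzmann equation}, J. Stat. Phys. 118 (2005), 333--342.
\bibitem{DL} R.~J.~DiPerna and P.-L.~Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.
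\bibitem{DR} J.~Dolbeault and G.~Rein, \emph{Time-dependent rescalings and Lyapunov functionals for the Vlasov-Poisson and Euler-Poisson systems, and for related models of kinetic equations, fluid dynamics and quantum physics}, arXiv:math/9910041.
\bibitem{DYZ} R.~Duan, T.~Yang and C.~Zhu, \emph{Boltzmann equation with external force and Vlasov-Poisson-Boltzmann system in infinite vacuum}, Discrete Contin. Dyn. Syst. 16 (2006), 253--277.
\bibitem{GMM} M.~P.~Gualdani, S.~Mischler and C.~Mouhot, \emph{Factorization of non-symmetric operators and exponential $H$-theorem}, arXiv:1006.5523.
\bibitem{G01} Y.~Guo, \emph{The Vlasov-Poisson-Boltzmann system near vacuum}, Comm. Math. Phys. 218 (2001), 293--313.
\bibitem{G02} Y.~Guo, \emph{The Vlasov-Poisson-Boltzmann system near Maxwellians}, Comm. Pure Appl. Math. 55 (2002), 1104--1135.
\bibitem{H} W.~Huang, \emph{Asymptotic behavior of the one-dimensional Vlasov-Poisson system with a repulsive harmonic potential}, arXiv:2610.02551.
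\bibitem{IRW} M.~Iacobelli, S.~Rossi and K.~Widmayer, \emph{On the stability of vacuum in the screened Vlasov-Poisson equation}, arXiv:2410.17978.
\bibitem{IS} R.~Illner and M.~Shinbrot, \emph{The Boltzmann equation: global existence for a rare gas in an infinite vacuum}, Comm. Math. Phys. 95 (1984), 217--226.
\bibitem{IPWW} A.~D.~Ionescu, B.~Pausader, X.~Wang and K.~Widmayer, \emph{On the asymptotic behavior of solutions to the Vlasov-Poisson system}, Int. Math. Res. Not. (2022), 8865--8889.
\bibitem{L94} P.-L.~Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications III}, J. Math. Kyoto Univ. 34 (1994), 539--584.
\bibitem{S07} J.~Schaeffer, \emph{Large-time behavior of a one-dimensional monocharged plasma}, Differential Integral Equations 20 (2007), 277--292.
\bibitem{T} L.~Tartar, \emph{Existence globale pour un syst\`eme hyperbolique semi-lin\'eaire de la th\'eorie cin\'etique des gaz}, S\'eminaire Goulaouic-Schwartz 1975--76, Expos\'e I.
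\bibitem{W} D.~Wynter, \emph{Global well-posedness and large data estimates for the 1D Boltzmann equation}, arXiv:2305.07626.
\bibitem{Z} Y.~Zhu, \emph{Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one}, arXiv:2612.02164.
\end{thebibliography}
\end{document}
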